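\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\ENR}{\operatorname{ENR}}
\newcommand{\ANR}{\operatorname{ANR}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\cLk}{\overline{\operatorname{Lk}}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inti}{\operatorname{int}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\cB}{\overline{B}}

\title{On locally contractible boundaries of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

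\begin{document}

\begin{abstract}
Bartels, L\"uck and Weinberger asked whether the boundary of a hyperbolic group can be an
$\ANR$ homology sphere without being a sphere. We show that this happens in every dimension
$d\ge 3$, which is the optimal range. The groups can be taken to be fundamental groups of
closed aspherical manifolds, and their boundaries then become manifolds after crossing with
any manifold of dimension at least $2$. In a second family of examples the boundary is not a
manifold although all its local fundamental groups are trivial.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{The motivating question by Bartels, L\"uck and Weinberger}

The boundary $\partial G$ of a hyperbolic group $G$ is compact, metrizable and
finite-dimensional. For such a space it is the same to be locally contractible, to be an
$\ANR$, and to be an $\ENR$. By an \emph{$\ENR$ homology $d$-sphere} we mean a compact
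$d$-dimensional $\ENR$ homology manifold with the homology of $S^d$. The following question
is raised at the end of~\cite{BLW}.

\begin{question}[Bartels--L\"uck--Weinberger]\label{que:BLW}
Is there a hyperbolic group whose boundary is an $\ENR$ homology sphere but not a sphere?
\end{question}

By Bestvina~\cite[Theorem~2.8]{Bes}, the boundary of a hyperbolic Poincar\'e duality group of
dimension $d+1$ has the local and global Steenrod homology of $S^d$. So the issue is whether
local contractibility is all that such a boundary needs in order to be a sphere. This is the
case for $d\le 2$, since homology manifolds of these dimensions are manifolds. A spherical
boundary is the hypothesis of the Cannon Conjecture, of which a proof has recently been
announced~\cite{OAI}, and of its high-dimensional analogue~\cite[Theorem~A]{BLW}.

\subsection{The main results}

We answer Question~\ref{que:BLW} in all the remaining dimensions.

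\begin{theorem}[$\ENR$ boundaries which are not spheres]\label{the:main}
For every $d\ge 3$ there is a closed aspherical topological manifold of dimension $d+1$ with
hyperbolic fundamental group $G$ satisfying:
\begin{enumerate}
\item\label{the:main:ENR} The boundary $\partial G$ is an $\ENR$ homology $d$-sphere and is
homotopy equivalent to $S^d$;
\item\label{the:main:singular} No point of $\partial G$ has a neighborhood homeomorphic to
$\IR^d$.
\end{enumerate}
For every $d\ge4$ infinitely many homeomorphism types of boundaries occur in this way.
\end{theorem}

A point $z$ of a space is \emph{$1$-LCC} if every neighborhood $O$ of $z$ contains a
neighborhood $O'$ such that all loops in $O'\setminus\{z\}$ are nullhomotopic in
$O\setminus\{z\}$. We tell the boundaries above from spheres by finding points which are not
$1$-LCC. Excluding such points does not change the answer.

\begin{theorem}[Examples with trivial local fundamental groups]\label{the:LCC}
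For every $d\ge3$ there is a torsion-free hyperbolic group $G$ which satisfies
assertions~\eqref{the:main:ENR} and~\eqref{the:main:singular} of Theorem~\ref{the:main} and
for which every point of $\partial G$ is $1$-LCC.
\end{theorem}

For manifold groups, on the other hand, the singularities always disappear stably.

\begin{theorem}[$\ENR$ boundaries are stably manifolds]\label{the:stable}
Let $M$ be a closed aspherical topological manifold of dimension $\ge4$ with hyperbolic
fundamental group $G$. If $\partial G$ is an $\ENR$, then $\partial G\times N$ is a
topological manifold for every manifold $N$ without boundary of dimension $\ge2$.
\end{theorem}

\subsection{The method and earlier work}

In their proof of the stable Cannon Conjecture, Ferry, L\"uck and Weinberger~\cite{FLW}
pull the boundary of a hyperbolic group back to a space on
which the group acts cocompactly, and then compare the local topology of this space with that
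of the boundary. We pull back the boundary of a \emph{free} group $V$ to a $V$-covering $\tB$
of a closed $d$-manifold. For suitable choices the result $\cB=\tB\cup\partial V$ is an $\ENR$
homology sphere with singularities in $\partial V$. We then embed $V$ in a hyperbolic group $G$
and construct a cell-like map $\partial G\to\cB$ which is one-to-one over $\partial V$, see
Theorem~\ref{the:realization}. This map transports the singularities to $\partial G$. It
belongs to a family of cell-like maps which is large enough to force $\partial G$ to be an
$\ENR$. Theorem~\ref{the:stable} is the argument with Quinn's obstruction from~\cite{BLW}
and~\cite[Section~12]{FLW}, run from the interior to the boundary.

The closest earlier examples are due to Davis--Januszkiewicz~\cite[Section~5]{DJ}, made
hyperbolic by Charney--Davis~\cite{CD}. They are closed aspherical manifolds of dimension
$\ge 5$ whose ideal boundaries are not spheres. Those built from double suspensions are
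relatives of the groups we get from Example~\ref{exa:suspension}. As far as we know, none of
these boundaries has been shown to be locally contractible. Trees of manifolds are realized as
boundaries by Fischer~\cite{Fis} and \'Swi\c{a}tkowski~\cite{Swi}, and boundaries of coned-off
hyperbolic manifolds are described by Kelln--Manning~\cite{KM}. Barrett~\cite{Bar} gives a
criterion for a boundary to be locally simply connected.

Several ingredients are borrowed. The idea of producing a nowhere Euclidean $\ENR$ by inserting
fake cells densely is Jakobsche's~\cite{Jak}. Our groups come from relative strict
hyperbolization, compare~\cite{Bel,DJW}, and the use of complements of $\pi$-balls in links goes
back to~\cite{DJ}. Schottky groups based on links were introduced by Freedman--Skora~\cite{FS}.
Lemma~\ref{lem:four_disks} is modeled on the dogbone spaces of Bing~\cite{Bing} and
Eaton~\cite{Eat}.

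\tableofcontents

\section{Short review of cell-like maps}

A \emph{compactum} is a compact metrizable space. A non-empty compactum is \emph{cell-like} if
every map from it to a $CW$-complex is nullhomotopic. The intersection of a decreasing sequence
of non-empty compacta is cell-like if each of them is nullhomotopic in its predecessor. A map of
compacta is \emph{cell-like} if all its fibers are. In particular such a map is surjective.

The first of the next two assertions is due to Sher~\cite{Sher}. For the second
see~\cite{Lac} or~\cite[Sections~16 and~17]{Dav}.

\begin{theorem}[Cell-like maps]\label{the:CE}
Let $f\colon X\to X'$ be a cell-like map of finite-dimensional compacta.
\begin{enumerate}
\item\label{the:CE:shape} The map $f$ is a shape equivalence. In particular, every map from $X$
to a $CW$-complex factorizes through $f$ up to homotopy;
\item\label{the:CE:ENR} If $X$ is an $\ENR$, then so is $X'$, and $f^{-1}(O)\to O$ is a homotopy
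equivalence for every open subset $O\subseteq X'$.
\end{enumerate}
\end{theorem}

By a \emph{class of degree $k$} on a compactum $A$ we mean a locally constant function
$A\to\IZ$ if $k=0$, a principal bundle with discrete structure group if $k=1$, and an element of
$\check H^k(A;\IZ)$ if $k\ge2$. It is \emph{trivial} if it is constant, has a section, or is
zero, respectively. The following facts are standard.

\begin{lemma}\label{lem:classes}\
\begin{enumerate}
\item\label{lem:classes:continuity} If a class on $A$ is trivial on the intersection of a nested
family of non-empty closed subsets, then it is trivial on a member of the family;
\item\label{lem:classes:Vietoris} Let $f\colon A\to A'$ be a surjective map of compacta such
that all classes of degree $<k$ on its fibers are trivial. Then a class of degree $k$ on $A$
which is trivial on every fiber is pulled back from $A'$;
\item\label{lem:classes:criterion} A non-empty finite-dimensional compactum is cell-like if and
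only if all classes on it are trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{lem:classes:continuity} A class which is trivial on a closed subset is trivial on a
neighborhood of it.
\\[1mm]
\eqref{lem:classes:Vietoris} For $k=0$ use that $f$ is a quotient map. For $k=1$ the bundle is
trivial over the preimages of the members of an open covering of $A'$. The transition functions
are constant on the fibers, which are connected, and hence descend to $A'$. For $k\ge2$ the
Leray spectral sequence gives an exact sequence
$\check H^k(A';\IZ)\to\check H^k(A;\IZ)\to H^0(A';R^kf_*\IZ)$, and the stalks of $R^kf_*\IZ$ are
the cohomology groups of the fibers.
\\[1mm]
\eqref{lem:classes:criterion} Classes are induced by maps to $CW$-complexes, which gives one
implication. Conversely, suppose that all classes on $A\subseteq\IR^m$ are trivial. Write $A$ as
a decreasing intersection of connected compact polyhedral neighborhoods $P_j$. The universal
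covering of $P_j$ is trivial over some $P_l$ by~\eqref{lem:classes:continuity}, so
$\{\pi_1(P_j)\}$ is pro-trivial. The reduced homology is pro-trivial by the universal
coefficient theorem. By the Hurewicz theorem for inverse sequences~\cite[Chapter~II]{MS} all
homotopy groups are pro-trivial. Since $\dim(P_l)\le m$, the inclusion $P_l\to P_j$ is
nullhomotopic for large $l$.
\end{proof}

\section{A criterion for local contractibility}

\begin{lemma}\label{lem:ENR_criterion}
Let $Z$ be a finite-dimensional compactum. Suppose that for every $z\in Z$ and every
neighborhood $O$ of $z$ there is a cell-like map $p$ from $Z$ onto a compact $\ENR$ with
$p^{-1}(p(z))\subseteq O$. Then $Z$ is an $\ENR$.
\end{lemma}

\begin{proof}
Embed $Z$ in $\IR^m$ and let $N(\eta)$ be its open $\eta$-neighborhood. We first show that for
every $\epsilon>0$ there is $\delta>0$ with the following property:
\begin{itemize}
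\item[$(*)$] For every $\eta>0$ there is $\eta'>0$ such that every subset of $N(\eta')$ of
diameter $<\delta$ is nullhomotopic in a subset of $N(\eta)$ of diameter $<\epsilon$.
\end{itemize}
For $z\in Z$ let $O_z\subseteq\IR^m$ be the open $\epsilon/3$-ball around $z$, and choose $p$
for $O_z\cap Z$. There are compact neighborhoods $C'\subseteq C$ of $p(z)$ such that
$p^{-1}(C)\subseteq O_z$ and $C'$ is nullhomotopic in $C$. Put $A_z=p^{-1}(C')$. For every
$\eta$ the inclusion $p^{-1}(C)\to O_z\cap N(\eta)$ factorizes through $p^{-1}(C)\to C$ up to
homotopy by Theorem~\ref{the:CE}~\eqref{the:CE:shape}. Hence $A_z$ is nullhomotopic in the open
set $O_z\cap N(\eta)$, and so is some neighborhood of $A_z$ in $\IR^m$.

Cover $Z$ by the interiors of finitely many $A_z$ and let $3\delta$ be a Lebesgue number. Given
$\eta$, choose $\eta'<\delta$ so that the $\eta'$-neighborhood of each of these $A_z$ is
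nullhomotopic in $O_z\cap N(\eta)$. A subset of $N(\eta')$ of diameter $<\delta$ lies in one of
these neighborhoods. This proves $(*)$.

Next we show that for every $\epsilon>0$ there is a compact polyhedral neighborhood
$P\subseteq N(\epsilon)$ of $Z$ which admits, for every $\eta>0$, a map $r\colon P\to N(\eta)$
fixing $Z$ and moving points by less than $\epsilon$. Put $\delta_m=\epsilon/3$. Choose
$\delta_{m-1},\dots,\delta_0$ such that $\delta_k\le\delta_{k+1}$ and $(*)$ holds with
$(\delta_{k+1},2\delta_k)$ in place of $(\epsilon,\delta)$. Take $P\subseteq N(\delta_0/3)$.
Given $\eta=\eta_m$, let $\eta_{m-1},\dots,\eta_0$ be the numbers successively provided by
$(*)$, with $\eta_k\le\eta_{k+1}$.

Triangulate $P$ with mesh less than $\min\{\eta_0,\delta_0/3\}$. Let $r$ be the identity on all
closed simplices meeting $Z$, and send each remaining vertex to a nearest point of $Z$. Extend
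$r$ over the skeleta so that every $k$-simplex goes to a subset of $N(\eta_k)$ of diameter
$<\delta_k$. This is possible by $(*)$, since the boundary of a $(k+1)$-simplex then has an image
of diameter $<2\delta_k$. Points are moved by less than $2\delta_0/3+\delta_m<\epsilon$.

Finally, let $P_j$ be the neighborhood for $\epsilon=2^{-j}$, and choose such maps
$r_j\colon P_j\to P_{j+1}$. The composites $r_j\circ\dots\circ r_1$ converge uniformly to a
retraction $P_1\to Z$.
\end{proof}

\section{Pulling back the boundary of a free group}

\subsection{Blocks}

A \emph{block of dimension $d\ge3$} is a closed connected PL $d$-manifold $B$ together with an
epimorphism $\varphi\colon\pi_1(B)\to V$ onto a non-trivial finitely generated free group. Let
$\tB\to B$ be the associated $V$-covering. Choose a $V$-map $f$ from $\tB$ to a Cayley tree
$\mathcal T$ of $V$. Pulling back the boundary of $\mathcal T\cup\partial V$ with $f$, in the
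sense of~\cite[Section~10]{FLW}, yields the space
\[
\cB=\tB\amalg\partial V.
\]
Its topology is generated by the open subsets of $\tB$ and the preimages of the open subsets of
$\mathcal T\cup\partial V$. It is a finite-dimensional compactum, namely the end compactification
of $\tB$. Since $\partial V$ can be covered by finitely many disjoint small open sets, we get for
any metric on $\cB$:
\begin{itemize}
\item[(E)] For every $\epsilon>0$ there is a compact set $A\subseteq\tB$ such that all connected
subsets of $\tB\setminus A$ have diameter $<\epsilon$ in $\cB$.
\end{itemize}
In particular the inclusion $\tB\to\cB$ is uniformly continuous for a $V$-invariant length
metric on $\tB$.

\begin{definition}[Spherical and bounding blocks]
A block is \emph{spherical} if there is a cell-like map $q\colon S^d\to\cB$. It \emph{bounds} if
$B$ is the boundary of a compact aspherical topological manifold $H$ with $\pi_1(H)=V$ such that
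the inclusion induces $\varphi$.
\end{definition}

\begin{lemma}\label{lem:complement}
Let $q\colon S^d\to P$ be a cell-like map onto a finite-dimensional compactum, $d\ge3$. Then $P$
is an $\ENR$ homotopy equivalent to $S^d$, and the complement of every point of $P$ is acyclic.
If $U\subseteq P$ is open and homeomorphic to $\IR^d$, then $P\setminus U$ is cell-like.
\end{lemma}

\begin{proof}
The first claim follows from Theorem~\ref{the:CE}~\eqref{the:CE:ENR} and Alexander duality. Let
$D_j\subseteq U$ correspond to the closed ball of radius $j$. Then $P\setminus\inti D_j$ is a
deformation retract of the complement of a point. So it is acyclic, and it is simply connected
by van Kampen's theorem. Thus $P\setminus U$ is a decreasing intersection of contractible
compacta.
\end{proof}

\begin{example}[Suspensions]\label{exa:suspension}
For $d\ge4$ there is a compact contractible smooth $d$-manifold $C$ whose boundary $\Sigma$ is
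not simply connected~\cite{Ker,Maz}. By taking boundary connected sums and using Grushko's
theorem we obtain infinitely many groups $\pi_1(\Sigma)$. Put $B=\Sigma\times S^1$ and let
$\varphi$ be the projection to $V=\IZ$. This block bounds $C\times S^1$, and $\cB$ is the
suspension of $\Sigma$. The homotopy sphere $C\cup(\Sigma\times[-1,1])\cup C$ is homeomorphic to
$S^d$. Collapsing each copy of $C$ to a point shows that the block is spherical. The two points
of $\partial V$ are not $1$-LCC.
\end{example}

\subsection{Blocks associated to links}

Consider a smooth link in $S^d$ consisting of unknotted $(d-2)$-spheres $s_1,\dots,s_k$ and
unknotted circles $\ell_1,\dots,\ell_k$. Suppose that each component is nullhomotopic in the
complement of any other single component. Let $V$ be free on $g_1,\dots,g_k$. Choose disjoint
closed tubular neighborhoods $T_{g_i}$ of $s_i$ and $T_{g_i^{-1}}$ of $\ell_i$, and let $E$ be
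the complement of their interiors.

The exterior of $\ell_i$ is an unknotted copy of $S^{d-2}\times D^2$. So we can let $g_i$ act on
$S^d$ by an orientation preserving diffeomorphism carrying this exterior onto $T_{g_i}$. For
each letter $x=g_i^{\pm1}$ we then have $x(S^d\setminus\inti T_{x^{-1}})=T_x$. For a reduced word
$hx$ put $T_{hx}=h(T_x)$. If $h\ne1$, then
\[
T_h=h(E)\cup\bigcup_{hx\text{ reduced}}T_{hx},
\]
and the sets $T_{hx}$ are disjoint and lie in the interior of $T_h$. Hence the translates of $E$
are glued according to the Cayley tree of $V$. They form a connected open set $\tB\subseteq S^d$
on which $V$ acts freely, properly and cocompactly, and $B=\tB/V$ is a block.

The complement of $\tB$ is the disjoint union of the sets $T_\xi=\bigcap_hT_h$, where
$\xi\in\partial V$ is an infinite reduced word and $h$ runs through its initial subwords.
Collapsing each $T_\xi$ to $\xi$ defines a continuous map $q\colon S^d\to\cB$. By our assumption
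$T_{hx}$ is nullhomotopic in $T_h$. Therefore $q$ is cell-like and the block is spherical.

\begin{example}[The Whitehead link]\label{exa:Whitehead}
Take $d=3$, $k=1$, and let $s_1\cup\ell_1$ be the Whitehead link. It is not split, so
$\partial E$ is incompressible in $E$. Hence all the tori $\partial T_h$ are $\pi_1$-injective
in $\tB$. Every neighborhood of a point of $\partial V$ contains such a torus, so the two points
of $\partial V$ are not $1$-LCC.

Alexander duality gives $H_1(\tB;\IZ)=0$. A closed orientable $3$-manifold with an epimorphism
of its fundamental group onto $\IZ$ with perfect kernel bounds a compact topological
$4$-manifold homotopy equivalent to $S^1$, the inclusion inducing that epimorphism,
see~\cite[Proposition~11.6A]{FQ}. Thus this block bounds.
\end{example}

\begin{example}[A commutator link]\label{exa:commutator}
Take any $d\ge3$ and $k=5$. Let $s_1\cup\dots\cup s_5$ be the trivial link. Its group is free on
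the meridians $m_1,\dots,m_5$. We let every $\ell_i$ represent the conjugacy class of
\[
\omega=\prod_{1\le j<l\le5}[m_j,m_l],
\]
in such a way that any two of the ten components form a trivial link. For $d\ge4$ this is
automatic, since $\omega$ dies when four meridians are killed and homotopic circles are
isotopic. For $d=3$ close up the pure braid with five straight strands and a sixth strand which
spells $\omega$. Any two of its strands form a trivial braid. Let $\ell_1,\dots,\ell_5$ be
$0$-framed parallel copies of the sixth component.

Now $T_{hx}$ lies in a smooth ball inside $\inti T_h$. So $T_\xi$ is the intersection of smooth
balls $Q_j$ with $Q_{j+1}\subseteq\inti Q_j$. The set $\inti Q_j\setminus T_\xi$ is simply
connected, being the increasing union of the sets $\inti Q_j\setminus Q_l$. By
Theorem~\ref{the:CE}~\eqref{the:CE:ENR} every point of $\partial V$ is $1$-LCC in $\cB$.
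\end{example}

The singularities in the last example are detected as follows.

\begin{lemma}\label{lem:four_disks}
In Example~\ref{exa:commutator}, every neighborhood of $\xi_0=g_1g_1g_1\cdots$ in $\cB$ contains
a loop $\gamma\subseteq\tB$ with the following property. If the boundaries of
$f_1,\dots,f_4\colon D^2\to\cB$ lie in $\tB$ and are freely homotopic to $\gamma$ in $\tB$, then
some point of $\partial V$ lies in the images of all four maps.
\end{lemma}

\begin{proof}
Let $g$ be a high power of $g_1$, and let $\gamma$ be a loop just outside $T_g$ which generates
$\pi_1(S^d\setminus T_g)\cong\IZ$. Consider the tree with root $g$ in which $h$ has the five
children $hg_1,\dots,hg_5$. Call a subtree $\mathcal S$ \emph{binary} if it contains $g$ and each
of its vertices has exactly two children in $\mathcal S$. Its ends form a closed subset
$\partial\mathcal S\subseteq\partial V$.

We claim that $\gamma$ is not nullhomotopic in $\cB\setminus\partial\mathcal S$. Let $X_n$ be the
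union of the $T_h$ for the $2^n$ vertices $h$ of $\mathcal S$ of depth $n$. By
Theorem~\ref{the:CE}~\eqref{the:CE:ENR} and compactness it suffices to show that all the maps
$\pi_1(S^d\setminus X_n)\to\pi_1(S^d\setminus X_{n+1})$ are injective.

Assume inductively that the components $T_h$ of $X_n$ lie in the interiors of disjoint smooth
balls $Q_h$. By van Kampen's theorem the map in question is the free product of the maps
\[
\pi_1(S^d\setminus T_h)\to\pi_1\bigl(S^d\setminus(T_{hg_j}\cup T_{hg_l})\bigr),
\]
where $hg_j$ and $hg_l$ are the children of $h$ in $\mathcal S$. After applying $h^{-1}$, the
source is the infinite cyclic group generated by one of the $\ell_i$, and the target is free on
$m_j,m_l$. The generator goes to a conjugate of $[m_j,m_l]^{\pm1}$, so the map is injective.
Moreover, $T_{hg_j}$ and $T_{hg_l}$ lie in disjoint balls. These can be chosen inside $Q_h$,
since the ball complementary to $Q_h$ can be shrunk and moved off them by an isotopy fixing
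$T_{hg_j}\cup T_{hg_l}$. This completes the induction and proves the claim.

Suppose that no point of $\partial V$ lies in all four images. By compactness there is a depth
$n$ such that, for each vertex $h$ of depth $n$, some $f_c$ misses all ends which begin with $h$.
Give $h$ such a color $c\in\{1,\dots,4\}$. Among five children two have the same color. So,
working towards the root, we can give every vertex of smaller depth a color shared by two of its
children. Let $c$ be the color of the root. Then there is a binary subtree $\mathcal S$ all of
whose vertices of depth $\le n$ have color $c$. The map $f_c$ misses $\partial\mathcal S$, which
contradicts the claim.
\end{proof}

\section{The hyperbolic group associated to a block}\label{sec:group}

The goal of this section and the next two is

\begin{theorem}[Realizing a block at infinity]\label{the:realization}
For every spherical block of dimension $d\ge3$ there is a torsion-free hyperbolic group $G$,
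containing $V$ as a quasiconvex subgroup, such that:
\begin{enumerate}
\item\label{the:realization:ENR} The boundary $\partial G$ is an $\ENR$ homology $d$-sphere and
is homotopy equivalent to $S^d$;
\item\label{the:realization:map} There is a cell-like map $p\colon\partial G\to\cB$ with
$p^{-1}(\xi)=\{\xi\}$ for all $\xi\in\partial V$;
\item\label{the:realization:points} Every $z\in\partial G$ is $1$-LCC, or $\{z\}$ is the preimage
of a point of $\partial V$ under some cell-like map $\partial G\to\cB$;
\item\label{the:realization:manifold} If the block bounds, then $G$ is the fundamental group of a
closed aspherical topological manifold of dimension $d+1$.
\end{enumerate}
\end{theorem}

Fix a spherical block. Let $L$ be the barycentric subdivision of a PL triangulation of $B$, with
the piecewise spherical metric in which all edges have length $\pi/2$. It is a flag complex, and
so are its coverings. Hence all of them are $\CAT(1)$, see~\cite[II.5.18]{BH}. We use the
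following case of the results of Charney--Davis~\cite[Sections~6 and~7]{CD}.

\begin{theorem}[Strict hyperbolization]
There is a finite connected piecewise hyperbolic simplicial complex $K$ which is locally
$\CAT(-1)$ and has a non-empty set of \emph{singular} vertices such that the link of each
singular vertex is isometric to $L$ and the link of every other point is a PL $d$-sphere.
\end{theorem}

To obtain this form, consider the union of those faces of the cube $[-1,1]^{L^{(0)}}$ whose free
coordinates span a simplex of $L$. All vertex links of this cube complex are $L$. It folds onto
the $(d+1)$-cube by multiplying the coordinates which belong to barycenters of the same
dimension. Strict hyperbolization replaces its cubes by hyperbolic manifolds with corners and
preserves their links. Let $K$ be a component of the result which contains a preimage of a
vertex, and call these preimages singular.

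Define a complex of groups over $K$ as follows. The local group is $V$ at the singular vertices
and trivial elsewhere. The twisting elements at a singular vertex are given by a $V$-valued
$1$-cocycle on the barycentric subdivision of its link which represents $\varphi$. The local
development there is a hyperbolic cone over $\tB$, and so it is $\CAT(-1)$. A complex of groups
with finitely many shapes and curvature $\le-1$ is developable, and its simply connected
development is $\CAT(-1)$, see~\cite[III.$\mathcal C$.4.17]{BH}.

We obtain a group $G$ acting isometrically on a complete $\CAT(-1)$ complex $Y$ with $Y/G=K$.
Call the preimages of the singular vertices \emph{singular} and all other points \emph{regular}.
Regular points have trivial stabilizers and the same links as their images. The stabilizer $V_w$
of a singular vertex $w$ is a copy of $V$, acting on $\Lk(w)\cong\tB$ by deck transformations.
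Since finite subgroups have fixed points, $G$ is torsion-free.

We write $\dist$ for the metric of $Y$ and $\angle$ for the length metric of a link, which we do
\emph{not} truncate at $\pi$. Let $\log_y\colon Y\setminus\{y\}\to\Lk(y)$ send $a$ to the initial
direction of the geodesic $[y,a]$. We recall the following facts from~\cite[I.5, I.7, II.2]{BH}.
\begin{itemize}
\item Small balls around $y$ are \emph{conical}, that is, isometric to balls around the tip of
the hyperbolic cone over $\Lk(y)$;
\item The path $[x,y]\cup[y,a]$ is a geodesic if and only if $\angle(\log_yx,\log_ya)\ge\pi$;
\item Outside a conical ball of radius $r$ the map $\log_y$ multiplies lengths of paths by at
most $1/r$.
\end{itemize}
Choose $\delta>0$ so that the $2\delta$-balls around the singular vertices are conical and
disjoint. Let $W\subseteq Y$ be the complement of the open $\delta$-balls around them, with its
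own path metric. It is connected, since the links are. So it is a proper geodesic space on which
$G$ acts freely, properly and cocompactly.

\begin{lemma}\label{lem:hyperbolic}
The group $G$ is hyperbolic and the subgroups $V_w$ are quasiconvex. There is a constant $\kappa$
such that every geodesic segment of $W$ has Hausdorff distance at most $\kappa$ in $Y$ from the
geodesic of $Y$ with the same endpoints.
\end{lemma}

\begin{proof}
The $1$-skeleton of $Y$ is a connected hyperbolic graph with finitely many orbits of edges and
trivial edge stabilizers. We check that it is fine, that is, each edge lies in only finitely
many circuits of a given length $n$. If such a circuit passes through a singular vertex $w$,
then its $n-2$ edges not containing $w$ stay a definite distance away from $w$. Applying
$\log_w$ bounds the angle between its two edges at $w$ in terms of $n$. Links are proper, and
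regular vertices have finite valence. So each edge of the circuit leaves only finitely many
choices for the next one.

Hence $G$ is hyperbolic relative to the $V_w$ in the sense of Bowditch~\cite{Bow}. Peripheral
subgroups are undistorted, and a group which is hyperbolic relative to hyperbolic subgroups is
hyperbolic, see~\cite[Lemma~5.4 and Corollary~2.41]{Osin}.

Cone off the cosets of representatives of the $V_w$ in a Cayley graph of $G$. The orbit map from
the resulting graph to $Y$ is a quasi-isometry, see~\cite[Theorem~5.1]{CC}. If uniformly
quasiconvex subgraphs of a hyperbolic graph are coned off, then old geodesics are uniformly
Hausdorff close to new ones in the new metric, see~\cite[Proposition~2.6]{KR}. The last assertion
now follows from the stability of quasi-geodesics in $W$ and in $Y$.
\end{proof}

From now on we identify $\partial G$ with $\partial W$ and regard $\partial V_w$ as a subspace
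of it.

\section{Directions and shadows}

For a regular point $y$ put $\cLk(y)=\Lk(y)\cong S^d$. For a singular vertex $y$ put
$\cLk(y)=\Lk(y)\cup\partial V_y\cong\cB$.

\begin{lemma}[Direction maps]\label{lem:direction}
For every $y\in Y$ there is a continuous map $p_y\colon\partial G\to\cLk(y)$ such that
$\log_y(a_i)\to p_y(z)$ whenever $a_i\in W$ converges to $z\in\partial G$. If $y$ is singular,
then $p_y^{-1}(\xi)=\{\xi\}$ for all $\xi\in\partial V_y$.
\end{lemma}

\begin{proof}
Let $R>0$ and let $A\subseteq\Lk(y)$ be compact. We first show that, outside a compact subset of
$W$, the map $\log_y$ is locally constant at every $a\in W$ with $\dist(y,a)\le R$ and
$\log_y(a)\in A$.

Suppose that $[y,a]$ passes through a singular vertex $w\ne y$ with
$\angle(\log_wy,\log_wa)>\pi$. This inequality persists for $a'$ near $a$. So $[y,a']$ passes
through $w$ as well, and $\log_y(a')=\log_y(a)$.

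Suppose that there is no such vertex. The geodesic $[y,a]$ meets at most $R/\delta+1$ of the
removed balls. Where it crosses the ball around $w$, the points of entry and exit make an angle
$\le\pi$ at $w$. We can therefore replace the crossing by a path in $W$ of length at most
$\pi\sinh\delta$. If $y$ itself lies in the ball around $w$, then the direction at $w$ of the
point of exit lies in $A$ if $y=w$, and within $\pi$ of $\log_wy$ otherwise. Hence $a$ lies in a
bounded subset of $W$ depending only on $y$, $R$ and $A$. This proves our first claim.

Let $a_i$ and $b_i$ converge to $z$. The geodesics $\gamma_i$ of $W$ from $a_i$ to $b_i$ leave
every compact set. Fix $R>\kappa$. If a geodesic of $W$ misses the open $R$-ball of $Y$ around
$y$, then the geodesic of $Y$ with the same endpoints misses the open $(R-\kappa)$-ball. By
comparison with the hyperbolic plane, these endpoints make an angle at most $\theta(R)$ at $y$,
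where $\theta(R)\to0$ for $R\to\infty$.

This applies to $\gamma_i$ if it misses the closed $R$-ball. Otherwise it applies to the parts of
$\gamma_i$ before its first and after its last visit to this ball. The part $\gamma_i'$ in between
stays in the $(R+\kappa)$-ball, since balls of $Y$ are convex. By our first claim, for any compact
$A$ and large $i$, the connected set $\log_y(\gamma_i')$ is a point or misses $A$. By (E) its
diameter in $\cLk(y)$ tends to zero. As $R$ was arbitrary and $\Lk(y)\to\cLk(y)$ is uniformly
continuous, the distance between $\log_y(a_i)$ and $\log_y(b_i)$ in $\cLk(y)$ tends to zero. Thus
$\log_y(a_i)$ has a limit $p_y(z)$ depending only on $z$. A diagonal argument shows that $p_y$ is
continuous.

Now let $y$ be singular and $\xi\in\partial V_y$. Taking the $a_i$ in a $V_y$-orbit shows
$p_y(\xi)=\xi$. Suppose that $p_y(z)=\xi$ and $a_i\to z$. Choose $h_i\in V_y$ so that the
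directions $h_i^{-1}\log_y(a_i)=\log_y(h_i^{-1}a_i)$ stay in a compact subset of $\Lk(y)$. Then
$h_i\to\xi$, and we may assume $h_i^{-1}\to\xi'\in\partial V_y$. If $z\ne\xi$, then the Gromov
products $(h_io\,|\,a_i)_o$ in $W$ are bounded for a base point $o$. Their sum with
$(h_i^{-1}o\,|\,h_i^{-1}a_i)_o$ is the distance from $o$ to $h_io$, which tends to infinity. So
$h_i^{-1}a_i\to\xi'$, and hence $\log_y(h_i^{-1}a_i)\to\xi'$. This contradicts the choice of the
$h_i$.
\end{proof}

\begin{definition}[Shadow]
For distinct points $x,y\in Y$ put
\begin{align*}
U(x,y)&=\{u\in\Lk(y)\mid\angle(u,\log_yx)<\pi\};\\
\Lambda(x,y)&=\cLk(y)\setminus U(x,y).
\end{align*}
The compact set $\Sh(x,y)=p_y^{-1}(\Lambda(x,y))$ is the \emph{shadow} of $y$ as seen from $x$.
\end{definition}

\begin{lemma}\label{lem:Lambda}
The set $U(x,y)$ is homeomorphic to $\IR^d$, and $\Lambda(x,y)$ is cell-like.
\end{lemma}

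\begin{proof}
An open ball of radius $\pi$ in a closed piecewise spherical $\CAT(1)$ PL manifold is an open
cell, see~\cite[Lemma~3b.1]{DJ}. This applies directly if $y$ is regular. If $y$ is singular, the
ball projects homeomorphically onto such a ball in a finite covering of $L$, since $V$ is
residually finite. Now apply Lemma~\ref{lem:complement}.
\end{proof}

In particular $\Lambda(x,y)$ meets $\Lk(y)$; for singular $y$ this holds because $\Lk(y)$ is
unbounded. So every geodesic segment of $Y$ extends to a ray. For each $y$ fix $r(y)>0$ such that
the closed $2r(y)$-ball around $y$ is conical and meets $W$ in a compact, possibly empty, set.

\begin{lemma}\label{lem:shadows}
Let $c$ be a unit speed geodesic of $Y$ starting at $x$.
\begin{enumerate}
\item\label{lem:shadows:nested} The shadows $\Sh(x,c(t))$ decrease with $t$, and
$\Sh(x,c(t))=\bigcap_{0<s<t}\Sh(x,c(s))$;
\item\label{lem:shadows:fiber} If $y'$ is the point at distance $r(y)$ from $y$ in the direction
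$u\in\Lk(y)$, then $p_y^{-1}(u)=\Sh(y,y')$. If moreover $u\in\Lambda(x,y)$, then $y\in[x,y']$ and
$p_y^{-1}(u)=\Sh(x,y')$;
\item\label{lem:shadows:onto} Every map $p_y$ is surjective;
\item\label{lem:shadows:ray} If $c$ is a ray, then $\bigcap_{t>0}\Sh(x,c(t))$ is a single point;
\item\label{lem:shadows:dichotomy} Every $z\in\partial G$ lies in $\partial V_w$ for a singular
vertex $w$, or arises from a ray as in assertion~\eqref{lem:shadows:ray}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_i\in W$ converge to $z$. Then $\dist(y,a_i)>2r(y)$ for large $i$. We claim
\[
z\in\Sh(x,y)\iff\dist(y,[x,a_i])\to0.\tag{$**$}
\]
The left side says that the Alexandrov angles $\alpha_i=\min\{\pi,\angle(\log_yx,\log_ya_i)\}$
tend to $\pi$. If they do, Euclidean comparison gives
$\dist(y,[x,a_i])\le\dist(x,y)\sin(\pi-\alpha_i)$ for large $i$. Conversely, suppose that
$y_i\in[x,a_i]$ converges to $y$. Put $\rho=\min\{r(y),\dist(x,y)/2\}$. The two points of
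$[x,a_i]$ at distance $\rho$ from $y_i$ are $2\rho$ apart. By convexity of the metric they lie
within $2\dist(y,y_i)$ of the points at distance $\rho$ from $y$ on $[y,x]$ and $[y,a_i]$. So the
distance between the latter two points tends to $2\rho$. In a conical ball this means
$\alpha_i\to\pi$, and $(**)$ follows.
\\[1mm]
\eqref{lem:shadows:nested} If $y_i\in[x,a_i]$ converges to $c(t)$, then $[x,y_i]$ converges to
$[x,c(t)]$. By $(**)$ the shadows decrease. If $z\in\Sh(x,c(s))$ for all $s<t$, then
$\limsup\dist(c(t),[x,a_i])\le t-s$ for all $s<t$, and so $z\in\Sh(x,c(t))$.
\\[1mm]
\eqref{lem:shadows:fiber} The geodesics $[y,a_i]$ are radial in the conical ball around $y$. So
$\log_y(a_i)\to u$ holds if and only if $\dist(y',[y,a_i])\to0$, and we can apply $(**)$. If
$u\in\Lambda(x,y)$, then $[x,y]\cup[y,y']$ is a geodesic, and hence
$\Lambda(x,y')=\Lambda(y,y')$.
\\[1mm]
\eqref{lem:shadows:onto} By Lemma~\ref{lem:direction} it suffices to consider $u\in\Lk(y)$. Take
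a ray $c'$ from $y$ in the direction $u$ and points $a_i\in W$ within $\delta$ of $c'(i)$. Then
$\log_y(a_i)\to u$, and a subsequence of the $a_i$ converges to a point of $\partial G$.
\\[1mm]
\eqref{lem:shadows:ray} The intersection is non-empty by~\eqref{lem:shadows:nested}
and~\eqref{lem:shadows:onto}. Let $z$ and $z'$ belong to it, and let $a_i\to z$ and $b_i\to z'$.
Given $t$, both $[x,a_i]$ and $[x,b_i]$ pass within $1$ of $c(t)$ for large $i$. The Gromov
product of $a_i$ and $b_i$ at $x$ in $Y$ is then at least $t-2$, and hence so is
$\dist(x,[a_i,b_i])$. By Lemma~\ref{lem:hyperbolic} the geodesics of $W$ from $a_i$ to $b_i$ leave
every compact set. Thus $z=z'$.
\\[1mm]
\eqref{lem:shadows:dichotomy} Let $x$ be regular. By~\eqref{lem:shadows:fiber} there is a
non-constant geodesic $c$ starting at $x$ with $z\in\Sh(x,c(t))$ for all $t>0$ in its domain. By
Zorn's lemma we can take $c$ maximal with this property. If it is not a ray, it contains its
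endpoint $y$ by completeness and~\eqref{lem:shadows:nested}. If $p_y(z)$ belonged to $\Lk(y)$, we
could prolong $c$ by~\eqref{lem:shadows:fiber} and~\eqref{lem:shadows:nested}. So $y$ is singular,
and $z\in\partial V_y$ by Lemma~\ref{lem:direction}.
\end{proof}

\section{Recognizing the boundary as an $\ENR$ homology sphere}

\begin{lemma}\label{lem:cell-like}
All shadows are cell-like. Hence $p_y\colon\partial G\to\cLk(y)$ is a cell-like map for every
$y\in Y$.
\end{lemma}

\begin{proof}
Every fiber of $p_y$ is a point or a shadow, so the second claim follows from the first. By
Lemma~\ref{lem:classes}~\eqref{lem:classes:criterion} we have to show that all classes of degree
$k$ on all shadows are trivial. We use induction over $k\ge0$.

Suppose that $\alpha$ is a non-trivial class of degree $k$ on $\Sh(x,y_0)$. By Zorn's lemma there
is a geodesic $c$ which starts at $x$, extends $[x,y_0]$, and is maximal with the property that
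$\alpha$ is non-trivial on $\Sh(x,c(t))$ for all $t\ge\dist(x,y_0)$ in its domain. By
Lemma~\ref{lem:classes}~\eqref{lem:classes:continuity} the class $\alpha$ is non-trivial on the
intersection of these shadows. Since all classes on a point are trivial, $c$ is not a ray by
Lemma~\ref{lem:shadows}~\eqref{lem:shadows:ray}. By
Lemma~\ref{lem:shadows}~\eqref{lem:shadows:nested} it is a closed segment $[x,y]$, and $\alpha$ is
non-trivial on $\Sh(x,y)$.

Consider the surjection
\[
p_y\colon\Sh(x,y)\to\Lambda(x,y).
\]
By Lemma~\ref{lem:direction} and Lemma~\ref{lem:shadows}~\eqref{lem:shadows:fiber}, each of its
fibers is a point or a shadow $\Sh(x,y')$ for which $[x,y']$ properly extends $[x,y]$. The class
$\alpha$ is trivial on each fiber. Otherwise it would also be non-trivial on the shadows of all
points between $y$ and $y'$, and $c$ would not be maximal. By the induction hypothesis all classes
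of degree $<k$ on the fibers are trivial.
Lemma~\ref{lem:classes}~\eqref{lem:classes:Vietoris} shows that the restriction of $\alpha$ to
$\Sh(x,y)$ is pulled back from $\Lambda(x,y)$. It is therefore trivial by Lemma~\ref{lem:Lambda},
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:realization}]
Let $G$ be the group of Section~\ref{sec:group}, and identify $V$ with $V_w$ for some singular
vertex $w$. Assertion~\eqref{the:realization:map} holds for $p=p_w$ by
Lemmas~\ref{lem:direction} and~\ref{lem:cell-like}.
\\[1mm]
\eqref{the:realization:ENR} Each $\cLk(y)$ is a compact $\ENR$ homotopy equivalent to $S^d$ by
Lemma~\ref{lem:complement}. For $z\in\partial G$, Lemma~\ref{lem:shadows}~\eqref{lem:shadows:dichotomy}
leaves two cases:
\begin{itemize}
\item[(a)] The set $\{z\}$ is the fiber of $p_y$ over a point of $\partial V_y$, for a singular
vertex $y$;
\item[(b)] The set $\{z\}$ is the decreasing intersection of the shadows $F_t=\Sh(x,c(t))$ along a
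ray $c$.
\end{itemize}
In case (b) the fiber of $p_{c(t)}$ through $z$ lies in $F_t$, and hence in any given neighborhood
of $z$ for large $t$. So Lemma~\ref{lem:ENR_criterion} applies and $\partial G$ is an $\ENR$. By
Theorem~\ref{the:CE}~\eqref{the:CE:ENR} each $p_y$ is a homotopy equivalence over every open set.
In particular $\partial G\simeq S^d$.

In case (a) the space $\partial G\setminus\{z\}$ is acyclic by Lemma~\ref{lem:complement}. In
case (b) it is the increasing union of the open sets $\partial G\setminus F_t\simeq U(x,c(t))$,
which are contractible. In both cases
$H_*(\partial G,\partial G\setminus\{z\})\cong\widetilde H_*(S^d)$. Hence $\partial G$ is a
homology $d$-manifold.
\\[1mm]
\eqref{the:realization:points} We have to show that $z$ is $1$-LCC in case (b). Let $O$ be a
connected open neighborhood of $z$. Take $t$ so large that $F_t\subseteq O$, and put $y=c(t)$. The
compact set $p_y(\partial G\setminus O)$ lies in a round closed ball $D$ of $U(x,y)\cong\IR^d$.
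Then $O$ is the union of $O\setminus F_t$ and the connected open set
$p_y^{-1}(\cLk(y)\setminus D)$. Their intersection is $p_y^{-1}(U(x,y)\setminus D)\simeq S^{d-1}$,
which is connected and simply connected. So $O\setminus F_t$ is connected, and
$\pi_1(O\setminus F_t)\to\pi_1(O)$ is injective by van Kampen's theorem. Letting $t\to\infty$, we
see that $\pi_1(O\setminus\{z\})\to\pi_1(O)$ is injective. Since $\partial G$ is locally
contractible, $z$ is $1$-LCC.
\\[1mm]
\eqref{the:realization:manifold} The quotient $W/G$ is a compact manifold whose boundary
components are copies of $B$. Attach a copy of $H$ to each of them to get a closed manifold $M$.
The $G$-covering $W\to W/G$ extends to a $G$-covering of $M$. Its total space arises from $Y$ by
replacing the $\delta$-ball around each singular vertex, which is a cone over $\tB$, by the
universal covering of $H$, which is contractible and has boundary $\tB$. It is therefore homotopy
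equivalent to the contractible space $Y$. Hence $M$ is aspherical with fundamental group $G$.
\end{proof}

\section{Proof of Theorems~\ref{the:main},~\ref{the:LCC} and~\ref{the:stable}}

The points of $\partial G$ with a Euclidean neighborhood form an open $G$-invariant set, and all
orbits in the boundary of a non-elementary hyperbolic group are dense, see~\cite[Section~4]{KB}.
So, in order to show that no point has such a neighborhood, it suffices to find one point without
one.

\begin{proof}[Proof of Theorem~\ref{the:main}]
Apply Theorem~\ref{the:realization} to the block of Example~\ref{exa:Whitehead} if $d=3$, and to a
block of Example~\ref{exa:suspension} if $d\ge4$. These blocks are spherical and bound. So we get
the manifold and assertion~\eqref{the:main:ENR}.

Let $\xi\in\partial V$. If $O$ runs through a basis of open neighborhoods of $\xi$ in $\cB$, then
$p^{-1}(O)$ runs through such a basis in $\partial G$. By
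Theorem~\ref{the:CE}~\eqref{the:CE:ENR} we have homotopy equivalences
\[
p\colon p^{-1}(O)\setminus\{\xi\}\xrightarrow{\simeq}O\setminus\{\xi\}.\tag{$\dagger$}
\]
Since $\xi$ is not $1$-LCC in $\cB$, it is not $1$-LCC in $\partial G$. As $d\ge3$, it has no
Euclidean neighborhood. This proves assertion~\eqref{the:main:singular}.

Say that a point $z$ has \emph{local fundamental group} $\Pi$ if it has a decreasing basis of open
neighborhoods $O_j$ such that the sets $O_j\setminus\{z\}$ are connected with fundamental group
$\Pi$ and the inclusions induce isomorphisms. By interleaving two such bases one sees that $z$
determines $\Pi$ up to isomorphism. For the blocks of Example~\ref{exa:suspension}, every point of
$\partial G$ which is not $1$-LCC has local fundamental group $\pi_1(\Sigma)$, by
Theorem~\ref{the:realization}~\eqref{the:realization:points} and the argument for $(\dagger)$. So
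the space $\partial G$ determines $\pi_1(\Sigma)$, and there are infinitely many choices for this
group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:LCC}]
Apply Theorem~\ref{the:realization} to the block of Example~\ref{exa:commutator}. All points of
$\partial V$ are $1$-LCC in $\cB$. By
Theorem~\ref{the:realization}~\eqref{the:realization:points} and the argument for $(\dagger)$, all
points of $\partial G$ are $1$-LCC.

Suppose that the point $\xi_0$ of Lemma~\ref{lem:four_disks} has an open neighborhood in
$\partial G$ which we can identify with $\IR^d$. Choose an open neighborhood $O$ of $\xi_0$ in
$\cB$ with $p^{-1}(O)\subseteq\IR^d$, and a loop $\gamma$ in $O\cap\tB$ as in that lemma. By
Theorem~\ref{the:CE}~\eqref{the:CE:ENR} there is a PL loop $\gamma'$ in $p^{-1}(O\cap\tB)$ such
that $p\circ\gamma'$ is freely homotopic to $\gamma$ in $\tB$. Extend $\gamma'$ to a PL map
$f\colon D^2\to\IR^d$.

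Put $v_1=0$. The triples $(v_2,v_3,v_4)\in\IR^{3d}$ for which the four maps $f+v_j$ have a common
image point form a polyhedron of dimension at most $8<3d$. Choose a triple outside it, so small
that the boundary loops stay homotopic to $\gamma'$ in $p^{-1}(\tB)$. Since $p$ is one-to-one over
$\partial V$, no point of $\partial V$ lies in the images of all four maps $p\circ(f+v_j)$. This
contradicts Lemma~\ref{lem:four_disks}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:stable}]
Put $n=\dim(M)$. The $\ENR$ $\partial G$ is a connected homology manifold of dimension $n-1\ge3$
by~\cite[Theorem~2.8]{Bes}. Pull back the boundary of a Rips complex of $G$ to the universal
covering $\widetilde M$. The result is a compact $\ENR$ containing $\partial G$ as a $Z$-set,
see~\cite[Section~10]{FLW} or~\cite[Theorem~2.4]{BLW}. Attaching a collar $\partial G\times[0,1)$
gives a connected $\ENR$ homology $n$-manifold $X$, see~\cite[Proposition~2.5 and Lemma~1.5]{BLW}.

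Quinn's obstruction $\iota$ of a connected $\ENR$ homology manifold does not change on passing to
a connected open subset. By theorems of Edwards and Quinn, in dimensions $\ge5$ such a space is a
manifold if and only if it has the disjoint disks property and $\iota=1$,
see~\cite[Theorem~1.3]{BLW}. Both $\widetilde M\times\IR$ and $\partial G\times\IR^2$ are open
subsets of $X\times\IR$. Hence
\[
\iota(\partial G\times\IR^2)=\iota(\widetilde M\times\IR)=1.
\]
The product of an $\ENR$ homology manifold of dimension $\ge3$ with $\IR^2$ has the disjoint disks
property, see~\cite[Section~26]{Dav}. So $\partial G\times\IR^2$ is a manifold. The claim follows,
since $N$ is covered by open sets homeomorphic to $\IR^2\times\IR^{\dim(N)-2}$.
\end{proof}

\begin{remark}[What remains open]
We do not decide whether every torsion-free hyperbolic group whose boundary is an $\ENR$ homology
sphere of dimension $\ge5$ is the fundamental group of a closed aspherical manifold. The proof of
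Theorem~\ref{the:stable} shows that a boundary with $\iota\ne1$ would give a counterexample.
\end{remark}

\end{document}
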